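\documentclass[reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\begin{document}

\title[Large deviations for extreme six-vertex paths]{Large deviations for the extreme paths of the six-vertex model in general domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a large deviation principle for the outermost paths of the six-vertex model with general fixed boundary conditions, for all weights with $a<b+c$, hence for all $\Delta<1$. Neither integrability nor monotonicity is used. As consequences, we prove for this model the tangent method of Colomo and Sportiello and the factorization conjectured by Debin and Ruelle.
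\end{abstract}

\maketitle

\section{Introduction}

The six-vertex model is one of the central models of planar statistical mechanics. Its configurations are families of up-right lattice paths that may touch but never share an edge. A vertex has weight $a$ if it carries zero or two paths, $b$ if one path goes straight through it, and $c$ if one path turns there. One sets $\Delta=(a^2+b^2-c^2)/2ab$. Fixed boundary conditions often leave a macroscopic region empty near a corner, and the limit of its boundary is called the arctic curve.

We first recall what is known. For $\Delta=0$ the model is a dimer model, to which the arctic circle theorem \cite{JPS} and the variational principle \cite{CKP} apply. For other weights, Colomo and Pronko \cite{CP} predicted the curve in the square with domain wall boundary conditions. This integrable domain has seen much recent progress, on the limit shape \cite{Bu,BO} and on edge fluctuations \cite{Li,AE}. We do not use those works.

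For generic domains, Colomo and Sportiello \cite{CS} proposed the \emph{tangent method}, which reads the curve off a boundary one-point function. It assumes that the outermost path behaves like a free path avoiding a deterministic obstacle. Debin, Granet and Ruelle \cite{DGR} derived tangency from that assumption. Debin and Ruelle \cite{DR} turned it into a precise conjecture: the contribution of finitely many outer paths factors out of the partition function. They verified it for the Aztec diamond and tested it on alternating sign matrices. Aggarwal \cite{Ag} proved the tangent method for $a=b=c$ on three-bundle domains, and related ideas give upper tails of line ensembles \cite{GH}. Both works rely on stochastic monotonicity, which the six-vertex model has only for $c\ge\max(a,b)$. To our knowledge, the tangent method in generic domains and the factorization conjecture have remained open. We derive both from a large deviation principle (LDP).

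Give the vertex $(x,y)$ the time $x+y$ and the position $x-y$. A \emph{walk} is a map $U:\{0,\dots,N\}\to\mathbb Z$ with steps $\pm1$ and $U(n)\equiv n \bmod 2$. A family $U=(U_1,\dots,U_M)$ is \emph{admissible} if $U_k\ge U_{k+1}$ and these two walks never coincide at two consecutive times. So $U_1$ is the path closest to the south-east. At an interior time, a walk \emph{turns} if its two adjacent steps differ, and two walks that coincide make a \emph{contact} (both then turn). Up to a factor depending only on $M$ and $N$, the six-vertex weight is
\[
\omega(U)=\kappa^{\#\text{turns}}\rho^{\#\text{contacts}},\qquad \kappa=c/b,\quad \rho=a^2/c^2 .
\]

\emph{Boundary data} are two admissible families $U^-\le U^+$ with the same endpoints. Let $\Omega_N$ be the set of admissible $U$ with $U^-\le U\le U^+$. Put $Z_N=\sum_{\Omega_N}\omega$ and $\PP=\omega/Z_N$. This describes any simply connected domain with a fixed boundary condition that can be prolonged outside it: $U^\pm$ are then the two extremal configurations. Throughout, we assume $a<b+c$ and the following.
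\begin{itemize}
\item[(H1)] $M=M_N\to\infty$, and $|U_k^\pm|\le C_0N$ for all $k$. In particular $M=O(N)$.
\item[(H2)] For each $k$, $U_k^\pm(N\cdot)/N$ converges uniformly to a function $u_k^\pm$.
\item[(H3)] For each $k$, the number of turns of $U_k^+$ is bounded in $N$.
\end{itemize}
Condition (H2) always holds along a subsequence. Condition (H3) says that the boundary seen by the outer paths is polygonal, with sides parallel to the lattice. It holds, for instance, in a rectangle with an arbitrary boundary condition. We write $u^\pm_\infty=\lim_k u_k^\pm$.

Let $\cC$ be the set of $1$-Lipschitz functions on $[0,1]$, with the uniform norm. Let $\cX$ be the set of sequences $\varphi_1\ge\varphi_2\ge\cdots$ in $\cC$, with the product topology. We study $\lambda^N=(\lambda^N_k)_{k\ge1}\in\cX$, where $\lambda_k^N(\tau)=U_{k\wedge M}(N\tau)/N$, interpolated linearly. We say that $w$ is the \emph{arctic curve} if
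\[
\lim_{k\to\infty}\limsup_{N\to\infty}\|\E\lambda_k^N-w\|=0.
\]
This condition involves only means. By compactness, it holds for some $w$ along a subsequence of any given subsequence.

For $\theta\in\R$, $v\in[-1,1]$ and $f\in\cC$, set
\begin{gather*}
\ell_\theta(v)=\frac{1+v}2\log(1+\kappa e^{\theta})+\frac{1-v}2\log(1+\kappa e^{-\theta}),\\
L(v)=\inf_\theta\ell_\theta(v),\qquad S(f)=\int_0^1L(f'(\tau))\,d\tau .
\end{gather*}
This is the action of a single path \cite{DGR}. If $g\le h$ in $\cC$ have the same endpoints, $\Phi(g,h)$ denotes the unique maximizer of $S$ between $g$ and $h$. Finally, put $\varphi_k^*=\Phi(u_k^-\vee w,u_k^+)$. The main result is the following.

\begin{theorem}\label{main}
If $w$ is the arctic curve, then $\lambda^N$ satisfies an LDP on $\cX$ at speed $N$, with good rate function
\[
I_w(\varphi)=\begin{cases}\sum_{k\ge1}\big(S(\varphi_k^*)-S(\varphi_k)\big)&\text{if } u_k^-\vee w\le\varphi_k\le u_k^+\text{ for all }k,\\ +\infty&\text{otherwise.}\end{cases}
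\]
Its only zero is $\varphi^*$, and $\varphi^*_k\downarrow w$.
\end{theorem}

In particular, if $u_k^\pm$ do not depend on $k$, then each $\lambda^N_k$ converges to $w$. The outermost path then has rate function $S(w)-S(f)$ for $w\le f\le u_1^+$, and $+\infty$ elsewhere.

The next result identifies $w$. Define the height function $H_U(n,u)=\#\{k:U_k(n)>u\}$ on the \emph{faces} $(n,u)$, $u\not\equiv n \bmod 2$. Call a continuous nonzero function $\fh$ on $[0,1]\times\R$ an \emph{optimal profile} if, for every $\delta>0$,
\[
\PP\Big(\sup_{n,u}|H_U(n,u)/N-\fh(n/N,u/N)|<\delta\Big)\ge e^{-o(N^2)} .
\]
Put $\Gamma_\fh(\tau)=\sup\{u:\fh(\tau,u)>0\}$.

\begin{theorem}\label{ident}
If $\fh$ is an optimal profile, then the arctic curve exists and equals $\Phi(\Gamma_\fh\vee u^-_\infty,u^+_\infty)$.
\end{theorem}

A limit shape is an optimal profile. So is any zero of the rate function of an LDP at speed $N^2$. Such principles are proved in \cite{LT} for general Lipschitz height functions, under regularity conditions on the boundary data. Monotonicity is used there to make the zero unique, which Theorem \ref{ident} does not require.

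We turn to the tangent method. Suppose that the first path goes around a south-east corner of the domain, in the following sense. There are times $n_0<n_1$, with $n_i/N\to\tau_i$, such that $U_1^-=U_1^+$ outside $(n_0,n_1)$. On $[n_0,n_1]$, the walk $U_1^+$ is one run of steps $+1$ followed by one run of steps $-1$. Let $R_N$ be the number of consecutive steps $+1$ of $U_1$ after time $n_0$. This is where the path leaves the south side.

\begin{theorem}\label{tangent}
In this setting, $\lambda_1^N$ converges in probability to a deterministic curve if and only if
$\Lambda(z)=\lim\frac1N\log\E z^{R_N}$ exists for all $z>1$. In that case $\Lambda$ is $C^1$. In the rescaled coordinates $(x,y)$ centred at the entry point, the limit curve is convex between entry and exit, and it is determined by its supporting lines
\begin{equation}\label{lines}
y=\frac{(z-1)(z-1+\kappa^2)}{\kappa^2z}\,\big(x-z\Lambda'(z)\big),\qquad z>1 .
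\end{equation}
\end{theorem}

These are the lines of \cite{CS}. Lastly, let $Z_N^{(k)}$ be the partition function for the boundary data $(U_j^\pm)_{j>k}$. The following is the conjecture of \cite{DR} for the six-vertex model.

\begin{theorem}\label{factor}
Fix $k$. The full system has arctic curve $w$ if and only if the system without its first $k$ paths does. In that case
\[
\lim_{N\to\infty}\frac1N\log\frac{Z_N}{Z_N^{(k)}}=\sum_{i=1}^kS(\varphi_i^*).
\]
\end{theorem}

\begin{remark}
\begin{enumerate}
\item The condition $\Delta<1$ means $a<b+c$ and $b<a+c$. By symmetry, the results then apply to all four kinds of corners. We do not treat the case $a=b+c$, nor the inner arctic curve for $\Delta<-1$.
\item Theorem \ref{factor} fails for $a>b+c$. In the domain wall square of side $n$ (so $N=2n$), one configuration alone gives $Z_N\ge(a/b)^{n^2-n}\kappa^n$. Since $Z_N^{(1)}=Z_{N-2}$, we get $\limsup\frac1N\log(Z_N/Z_N^{(1)})\ge\log(a/b)$. But $S\le\log(1+\kappa)<\log(a/b)$.
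\item The proofs are unchanged if $\rho$ varies arbitrarily from vertex to vertex within a compact subset of $(0,(1+1/\kappa)^2)$.
\end{enumerate}
\end{remark}

The strategy comes from the work of Donati-Martin and Ma\"\i da \cite{DM} on the largest eigenvalue of Hermitian Brownian motion. There, the bulk does not move at speed $N$ and only finitely many particles can leave it. These are grouped, on short time intervals, into clusters separated by gaps. An exponential martingale built on the centre of mass of each cluster then bounds their cost, whatever happens inside the cluster. We use the same scheme.

In \cite{DM}, the rigidity of the bulk and the bound on the number of outliers come from exact formulas, which are not available here. We obtain both from the centre-of-mass martingale itself. To do so, we combine it with an exchange of height functions, a relative of Sheffield's cluster swapping \cite{Sh}, and with an iteration in the style of De Giorgi. A pigeonhole argument then shows that the outer paths gain nothing by sticking to the bulk.

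Section \ref{s:action} studies the action and Section \ref{s:mart} the martingales. Section \ref{s:move} computes the cost of moving finitely many paths, and Section \ref{s:bulk} controls the bulk. Theorems \ref{main} and \ref{ident} are proved in Section \ref{s:ldp}, and Theorems \ref{tangent} and \ref{factor} in Section \ref{s:contr}.

\section{The action}\label{s:action}

For $|v|<1$, the function $\theta\mapsto\ell_\theta(v)$ is strictly convex. Its minimizer $\theta(v)$ solves
\begin{equation}\label{theta}
\frac{1-v}{1+v}=\frac{\kappa+e^{\theta}}{\kappa+e^{-\theta}},
\end{equation}
so $v\mapsto\theta(v)$ is a decreasing diffeomorphism from $(-1,1)$ onto $\R$. We have
\begin{equation}\label{tang}
\ell_{\theta(v)}(s)=L(v)+L'(v)(s-v),\qquad L'(v)=\frac12\log\frac{1+\kappa e^{\theta(v)}}{1+\kappa e^{-\theta(v)}} .
\end{equation}
Hence $L''<0$, and $L'$ has only logarithmic singularities at $\pm1$. It follows that $L$ is $\frac12$-H\"older on $[-1,1]$, with $L(\pm1)=0$.

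\begin{lemma}\label{action}
\begin{enumerate}
\item $S$ is upper semicontinuous, and $S(f\vee g)+S(f\wedge g)=S(f)+S(g)$.
\item $\Phi(g,h)$ is well defined and nondecreasing in $g$ and $h$. It is concave on every interval where it is strictly below $h$.
\item If $f\le h$ in $\cC$, then $S((f+\delta)\wedge h)\to S(f)$ as $\delta\downarrow0$.
\item Let $f\ge g$ on an interval $J$, with equality at both ends and $g$ concave on $J$. Then $\int_JF(f')\le\int_JF(g')$ for every continuous concave $F$ on $[-1,1]$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Jensen's inequality and Lebesgue's differentiation theorem, $S(f)$ is the infimum of the actions of the polygonal interpolations of $f$. So $S$ is upper semicontinuous. Two Lipschitz functions have the same derivative a.e.\ on the set where they agree. This gives the rest of (1), and also (3).

Compactness and strict concavity give existence and uniqueness in (2). If $g\le\tilde g$ and $h\le\tilde h$, the minimum of the two maximizers competes in the first problem and their maximum in the second. Monotonicity then follows from (1) and uniqueness. Raising a function to its chord on a small interval where it lies below that chord increases $S$, which gives the concavity.

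For (4), it is enough to treat $F(v)=-(v-s)_+$, since these functions and the affine ones generate the concave functions. If $J$ starts at $0$ and $f(0)=0$, then $\int_J(f'-s)_+\ge\max_J(f-s\tau)\ge\max_J(g-s\tau)=\int_J(g'-s)_+$.
\end{proof}

\begin{lemma}\label{tube}
Let $G$ be $1$-Lipschitz on an integer interval of length $n$, and let $16\le m\le n$. The walks $V$ on this interval with $|V-G|\le m$ have total weight at least $\exp(\int L(G')-Cnm^{-1/2})$, where $C=C(\kappa)$.
\end{lemma}

\begin{proof}
Consider first the walks with $X\ge1$ steps $+1$ and $Y\ge1$ steps $-1$ from a given point, and put $p=X+Y$. For each $j\ge1$, their total weight is at least $\binom{X-1}{j-1}\binom{Y-1}{j-1}\kappa^{2j-1}$. Let $j_0\in(0,X\wedge Y)$ solve $j_0^2=\kappa^2(X-j_0)(Y-j_0)$. Then $X/(X-j_0)=1+\kappa e^\theta$ and $Y/(Y-j_0)=1+\kappa e^{-\theta}$ for some $\theta$. With $j=\lceil j_0\rceil$, Stirling's formula bounds the logarithm of the weight from below by
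\[
p\,\ell_\theta\big(\tfrac{X-Y}p\big)-C\log p\ \ge\ p\,L\big(\tfrac{X-Y}p\big)-C\log p .
\]
The last bound is also valid if $XY=0$.

Now cut the interval into blocks of length between $m/8$ and $m/4$. At each cut, make $V$ pass through the largest point of the right parity that is at most $G$. Consecutive such points can be joined, and every walk through them stays within $m$ of $G$. On each block the slope differs from the mean slope of $G$ by $O(1/m)$. The H\"older bound and Jensen's inequality give an error $O(m^{1/2})$ per block.
\end{proof}

\section{Exponential martingales and clusters}\label{s:mart}

Let $\rho_*=(1+1/\kappa)^2$, and let $\omega_*$ be the weight $\omega$ with $\rho$ replaced by $\rho_*$. The assumption $a<b+c$ says exactly that $q:=\rho/\rho_*<1$. This section proves that a cluster of paths weighs no more than independent paths.

\begin{proposition}\label{cluster}
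Let $\varphi_1\ge\dots\ge\varphi_K$ in $\cC$ and $\eps>0$. For $\delta$ small and $N$ large, the admissible families with $\|U_i(N\cdot)/N-\varphi_i\|\le\delta$ for all $i\le K$ have total $\omega_*$-weight at most $\exp(N(\sum_iS(\varphi_i)+\eps))$.
\end{proposition}

The tool is the next lemma. It says that the tilted weights are dominated by those of a stochastic six-vertex model \cite{GS}.

\begin{lemma}\label{mart}
Fix $K$ starting points at time $n_0$, and reals $\theta_t$ for $n_0<t\le n_1$. Summing over admissible families on $[n_0,n_1]$ with these starting points,
\[
\sum_U\omega_*(U)\exp\Big(-\sum_{i,t}\ell_{\theta_t}\big(U_i(t)-U_i(t-1)\big)\Big)\le C^K\exp\Big(K\sum_t|\theta_{t+1}-\theta_t|\Big),
\]
where $C=C(\kappa)$.
\end{lemma}

\begin{proof}
Put $g_\theta(1)=1$ and $g_\theta(-1)=(e^\theta+\kappa)/(1+\kappa e^\theta)$. Then $|\log g_\theta|\le|\log\kappa|$ and $|\partial_\theta\log g_\theta|\le1$. For a walk that is alone at its vertex, with incoming step $s$, one checks that
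\[
\sum_{s'=\pm1}\kappa^{\mathbf 1_{s'\ne s}}e^{-\ell_\theta(s')}g_\theta(s')=g_\theta(s).
\]
At a contact, the incoming steps are $\pm1$ and so are the outgoing ones. The corresponding factor is
\[
\kappa^2\rho_*e^{-\ell_\theta(1)-\ell_\theta(-1)}=\frac{(1+\kappa)^2}{1+\kappa^2+2\kappa\cosh\theta}\le1 .
\]
Let $F_t$ be the sum in the statement for families on $[n_0,t]$, with the extra factor $\prod_ig_{\theta_t}(U_i(t)-U_i(t-1))$. The two displays give $F_{t+1}\le e^{K|\theta_{t+1}-\theta_t|}F_t$, and $F_{n_0+1}\le C^K$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cluster}]
Divide $[0,1]$ into $R$ equal intervals. On each interval $J$, link $i$ and $i+1$ if $\varphi_i$ and $\varphi_{i+1}$ meet in $J$, and call the resulting classes clusters. For small $\delta$, walks from different clusters have no contact during $NJ$. The weight therefore factorizes over intervals and clusters, up to a bounded factor. The positions at the cuts contribute a polynomial factor.

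Apply Lemma \ref{mart} to each cluster $Q$, with a constant $\theta$. Since $\ell_\theta$ is affine, the exponent depends only on the displacement of the centre of mass. Let $v_{J,Q}$ be the mean slope on $J$ of $|Q|^{-1}\sum_{i\in Q}\varphi_i$. Letting $N\to\infty$, then $\delta\to0$, and optimizing each $\theta$, we bound the exponential rate by
\[
\sum_{J,Q}|J|\,|Q|\,L(v_{J,Q})=\sum_i\int_0^1L(v_i^R(\tau))\,d\tau .
\]
Here $v_i^R(\tau)=v_{J,Q}$ for $\tau\in J$ and $i\in Q$.

Let $\tau\in(0,1)$ be a point where all $\varphi_i$ are differentiable. For large $R$, the curves in the cluster of $i$ all pass through $(\tau,\varphi_i(\tau))$. Being ordered, they have the same derivative there. Hence $v_i^R(\tau)\to\varphi_i'(\tau)$, and dominated convergence finishes the proof.
\end{proof}

\section{Moving finitely many paths}\label{s:move}

We write $\PP(\cO)$ for $\PP(\lambda^N\in\cO)$, and $U_{\le j}$, $U_{>j}$ for the upper and lower parts of a family.

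\begin{proposition}\label{move}
Let $\varphi,\psi\in\cX$, with $u_k^-\le\psi_k\le u_k^+$ for all $k$ and $\psi_k=\varphi_k$ for large $k$. For every $\eps>0$ and every neighbourhood $\cO'$ of $\psi$, there is a neighbourhood $\cO$ of $\varphi$ such that, for large $N$,
\[
\PP(\cO')\ge\PP(\cO)\exp\Big(N\sum_k\big(S(\psi_k)-S(\varphi_k)\big)-\eps N\Big).
\]
On the left one may also require that $U_1(n)=U_1^+(n)$ whenever $\psi_1(n/N)=u_1^+(n/N)$.
\end{proposition}

We remove some outer paths and insert new ones. When $a>c$, contacts are rewarded, so the place where we cut has to be chosen with care.

\begin{lemma}\label{remove}
For $\eps>0$ there is an integer $R$ with the following property. Let $\varphi\in\cX$ and $K\ge1$, and put $\cO=\{\chi:\|\chi_i-\varphi_i\|<\delta,\ i\le K+R+1\}$. Let $Y_j$ be the total weight of the distinct lower parts $U_{>j}$ of configurations with $\lambda^N\in\cO$. For $\delta$ small and $N$ large, there is $j\in[K,K+R]$ such that
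\[
Z_N\PP(\cO)\le Y_j\exp\Big(N\sum_{i\le j}S(\varphi_i)+\eps N\Big).
\]
\end{lemma}

\begin{proof}
Let $\gamma_j\le N$ be the number of contacts between $U_j$ and $U_{j+1}$. Then
\[
\omega(U)\le\omega_*(U_{\le j})\,\omega(U_{>j})\;q^{\gamma_1+\dots+\gamma_{j-1}}\rho_*^{\gamma_j}.
\]
We claim that, if $R=R(\eps)$ is large, every $U$ has an index $j\in[K,K+R]$ with $q^{\gamma_1+\dots+\gamma_{j-1}}\rho_*^{\gamma_j}\le e^{\eps N/2}$. Otherwise $\gamma_j>\eps N/(2\log\rho_*)$ for all these $j$. For $j=K+R$, the product is then at most $q^{R\eps N/(2\log\rho_*)}\rho_*^N\le1$, a contradiction.

Split the sum according to $j$, keep the largest of the $R+1$ terms, and apply Proposition \ref{cluster} to $U_{\le j}$.
\end{proof}

\begin{lemma}\label{insert}
Let $\psi_1\ge\dots\ge\psi_j$ in $\cC$ satisfy $u_i^-\le\psi_i\le u_i^+$, and let $\eps>0$. For $\delta$ small and $N$ large, the following holds. Let $U_{>j}$ be admissible, lie between $U^-_{>j}$ and $U^+_{>j}$, and satisfy $U_{j+1}\le N(\psi_j(\cdot/N)+\delta)$. Consider its completions $(W,U_{>j})\in\Omega_N$ such that $\|W_i(N\cdot)/N-\psi_i\|\le4\delta$ for $i\le j$, and $W_1(n)=U_1^+(n)$ whenever $\psi_1(n/N)=u_1^+(n/N)$. Their total weight is at least
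\[
\omega(U_{>j})\exp\Big(N\sum_{i\le j}S(\psi_i)-\eps N\Big).
\]
\end{lemma}

\begin{proof}
Let $V_i$ be any walk within $\delta N/3j$ of $N(\psi_i(\cdot/N)+2\delta+(j-i)\delta/j)$. By Lemma \ref{tube}, these families have total weight at least $\exp(N\sum S(\psi_i)-o(N))$. They satisfy $V_1>\dots>V_j>U_{j+1}$ and $V_i\ge U_i^-$.

Put $W_i=V_i\wedge U_i^+$, and write $W_{j+1}=U_{j+1}$. If $W_i(n)=W_{i+1}(n)$, then $W_i(n)<V_i(n)$, which forces $U_i^+(n)=U_{i+1}^+(n)$. Hence $(W,U_{>j})$ is admissible. By (H3), the $W_i$ take part in only a bounded number of contacts. The other requirements on $W$ are clear.

On each straight piece of $U_i^+$, the difference $V_i-U_i^+$ is monotone, even, and at most $4\delta N$. A step of $W_i$ differs from that of $V_i$ only if this difference changes while being nonnegative. This happens at most $2\delta N$ times per piece. So $V$ and $W$ differ in at most $C_j\delta N$ steps, and their weights differ by a factor $e^{O(\delta N)}$. Each $W$ comes from at most $e^{O(\delta\log(1/\delta)N)}$ families $V$.
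\end{proof}

\begin{proof}[Proof of Proposition \ref{move}]
Choose $K$ so large that $\psi_k=\varphi_k$ for $k>K$, and that $\cO'$ contains a neighbourhood of $\psi$ defined by the first $K$ coordinates. Apply Lemma \ref{remove} with a small $\delta$. The lower parts counted by $Y_j$ satisfy $U_{j+1}\le N(\psi_j(\cdot/N)+\delta)$, because $\varphi_{j+1}=\psi_{j+1}\le\psi_j$. Lemma \ref{insert} gives $Z_N\PP(\cO')\ge Y_j\exp(N\sum_{i\le j}S(\psi_i)-\eps N)$. Comparing the two bounds proves the result, with $2\eps$ in place of $\eps$.
\end{proof}

\section{Only finitely many paths can leave the bulk}\label{s:bulk}

A \emph{barrier} is a $C^2$ function $B$ on a closed interval $J\subset[0,1]$, with $B''<0$ and $|B'|<1$. In this section $B$ is fixed, and $n_0<n_1$ are the extreme integers of $NJ$. We also fix $k_0$ such that $u^-_{k_0}<B$ on $J$. Constants may depend on $B$ and $k_0$, and $N$ is large.

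A walk \emph{crosses level $y$} if it exceeds $N(B(n/N)+y)$ at some time $n\in[n_0,n_1]$. Let $\nu(y)$ be the number of walks that cross level $y$. Let $\cE_k$ be the event that $U_k(n)\le NB(n/N)$ at the two times $n=n_0,n_1$. Our goal is the following comparison between two independent samples.

\begin{proposition}\label{compare}
For all $\delta\in(0,1]$ and $A>0$ there is $K_1$ such that, for large $N$,
\[
\PP\big(\cE_{k_0},\ \nu(\delta)\ge K_1\big)\ \PP\big(\nu(0)<k_0\big)\le e^{-AN}.
\]
\end{proposition}

\subsection{Exchanging two families}

Let $U,V$ be admissible families of $p$ walks each, on a common time interval of length at most $N$. For an integer shift $k\ge0$, define
\[
U^\wedge_i=U_i\wedge V_{i-k},\qquad U^\vee_i=U_{i+k}\vee V_i\qquad(1\le i\le p),
\]
with $V_i=+\infty$ for $i\le0$ and $U_i=-\infty$ for $i>p$. Without monotonicity, this exchange may lose weight. The loss is small for a well-chosen shift.

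\begin{lemma}\label{swap}
The families $U^\wedge$ and $U^\vee$ are admissible. Let $\mathcal K$ be a set of $d$ shifts and $\mathcal A$ a set of pairs $(U,V)$. Let $\mathcal A_k$ be the image of $\mathcal A$ under the exchange with shift $k$. Then
\[
\sum_{\mathcal A}\omega(U)\omega(V)\le(Cd)^{2p(N+1)/d}\sum_{k\in\mathcal K}\sum_{\mathcal A_k}\omega(U^\wedge)\omega(U^\vee).
\]
\end{lemma}

\begin{proof}
Height functions of admissible families of $p$ walks are characterized by two conditions. They satisfy $H(n\pm1,u-1)-H(n,u)\in\{0,1\}$, and they equal $0$ for large $u$ and $p$ for very negative $u$. These conditions hold for
\[
H_{U^\wedge}=H_U\wedge(H_V+k),\qquad H_{U^\vee}=(H_U-k)\vee H_V ,
\]
which proves admissibility.

The weight of a vertex depends only on the height differences between the adjacent faces. The oscillation of the height over these faces is the number of walks at the vertex. Put $D=H_U-H_V$. Call a vertex \emph{$k$-critical} if $D>k$ on one adjacent face and $D\le k$ on another. At a non-critical vertex, the two local configurations are either kept or exchanged, so the product of their weights is unchanged.

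The number of shifts for which a given vertex is critical is at most the number of walks of $U$ and $V$ through it. Hence some $k\in\mathcal K$ has at most $s=2p(N+1)/d$ critical vertices. For this $k$, we have $\omega(U)\omega(V)\le C^s\omega(U^\wedge)\omega(U^\vee)$.

To recover $(U,V)$ from $(U^\wedge,U^\vee)$ and $k$, it is enough to know the set $\{D>k\}$. Since $D=0$ for large $u$, it is enough to know the vertices where $\mathbf 1_{D>k}$ differs between the faces just above and just below. There are at most $s$ of them. As $H_{U^\wedge}+H_{U^\vee}=H_U+H_V$, they lie among the at most $ds$ vertices visited by $U^\wedge$ or $U^\vee$. This leaves at most $(ed)^s$ possibilities.
\end{proof}

\subsection{An estimate at one scale}

\begin{lemma}\label{step}
There are $c_1,C_1>0$ with the following property. Let $y\ge0$, let $K$ be a positive integer, and let
\[
C_1\max\big((K/N)^{1/6},K^{-1/3}\big)\le\delta\le1 .
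\]
Then
\[
\PP\big(\cE_{\lceil K/4\rceil},\ \nu(y)\le4K,\ \nu(y+\delta)\ge K\big)\le e^{-c_1\delta^2KN}.
\]
\end{lemma}

\begin{proof}
Note that $K\ge C_1^3$, so we may assume $K\ge4k_0$. We may also assume $M\ge K$. Put
\[
p=4K\wedge M,\qquad \eta=c_2\delta^2,\qquad m=\lfloor\eta N/13K\rfloor,
\]
where $c_2\le1/2$ will be chosen small. Let $G$ be the linear interpolation of $n\mapsto N(B(n/N)+y)$ on $[n_0,n_1]$. Put $v_t=G(t)-G(t-1)$ and $\Sigma=\sum_tL(v_t)$.

Let $V_i$, for $i\le p$, be any walks on $[n_0,n_1]$ within $m$ of $G+3m(p+1-i)$. They are strictly ordered and lie in $(G,G+\eta N]$. By Lemma \ref{tube},
\begin{equation}\label{lowV}
\sum_V\omega(V)\ge\exp\big(p\Sigma-CpNm^{-1/2}\big).
\end{equation}

Let $U$ belong to the event in the statement. Exchange $U_{\le p}$ and $V$ on $[n_0,n_1]$, with an integer shift $k\in[K/4,K/2]$. Only walks of index larger than $k$ are lowered, and only where they are above $G$. They do not move at times $n_0$ and $n_1$, and they stay above $U^-_{k_0}$. The walks of index larger than $p$ are not above $G$. So $U^\wedge$, completed by the unchanged part of $U$, belongs to $\Omega_N$. The weight coupling it to that unchanged part varies by a factor at most $C^N$.

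The family $U^\vee$ lies above $G$ and has the same endpoints as $V$. At least $K-k\ge K/2$ of its walks cross level $y+\delta$. Let $\mathcal S$ be the set of admissible families on $[n_0,n_1]$ with these properties, for some $V$. Apply Lemma \ref{swap} for each value of the unchanged part, and sum. If $P$ is the probability to be bounded, we get
\begin{equation}\label{afterswap}
P\sum_V\omega(V)\le e^{CN\log K}\sum_{W\in\mathcal S}\omega(W).
\end{equation}

We bound the last sum by Lemma \ref{mart}, with $\theta_t=\theta(v_t)$. This sequence is monotone and bounded. Also $L'(v_{t+1})-L'(v_t)\ge c_3/N$ for some $c_3>0$, since $B''<0$ and $L''<0$. For $W\in\mathcal S$, put $E_i=W_i-G\ge0$. By \eqref{tang} and summation by parts,
\begin{align*}
\sum_t\ell_{\theta_t}\big(W_i(t)-W_i(t-1)\big)&=\Sigma+\sum_tL'(v_t)\big(E_i(t)-E_i(t-1)\big)\\
&\le\Sigma+C\eta N-\frac{c_3}N\sum_{n_0<t<n_1}E_i(t).
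\end{align*}
The function $E_i$ is $2$-Lipschitz and is at most $\delta N/2$ at both ends. So if it exceeds $\delta N$ somewhere, the last sum is at least $\delta^2N^2/8$. There are at most $(2m+1)^p$ choices of starting points. Since $\omega\le\omega_*$, Lemma \ref{mart} gives
\[
\sum_{\mathcal S}\omega(W)\le\big(C(2m+1)\big)^p\exp\big(p\Sigma+Cp\eta N-c_3\delta^2KN/16\big).
\]
Combine this with \eqref{lowV} and \eqref{afterswap}, using $\log(2m+1)\le CNm^{-1/2}$:
\[
\frac{\log P}{KN}\le C\Big(\frac{\log K}K+\eta+m^{-1/2}\Big)-\frac{c_3\delta^2}{16}.
\]
Choose $c_2$ small, and then $C_1$ large. The conditions on $\delta$ ensure that $16\le m\le n_1-n_0$, and that each of the three error terms is at most $c_3\delta^2/100$.
\end{proof}

\subsection{From a mesoscopic number of paths to a bounded number}

\begin{lemma}\label{iterate}
For $\delta\in(0,1]$ there is $\eps_0>0$ with the following property. For every $A$ there is $K_1$ such that, for $y\ge0$ and large $N$,
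\[
\PP\big(\cE_{k_0},\ \nu(y)\le\eps_0N,\ \nu(y+\delta)\ge K_1\big)\le e^{-AN}.
\]
\end{lemma}

\begin{proof}
Put $K_j=4^{j-1}K_1$, and let $s$ be the first index with $K_s\ge\eps_0N$. For $j<s$, put $\delta_j=C_1((K_j/N)^{1/6}+K_j^{-1/3})$. Then $\sum_j\delta_j\le C(\eps_0^{1/6}+K_1^{-1/3})\le\delta$, if $\eps_0$ is small and $K_1\ge4k_0$ is large.

Set $y_s=y$ and $y_j=y_{j+1}+\delta_j$. On the event in the statement, $\nu(y_s)\le K_s$ and $\nu(y_1)\ge K_1$. The largest $j<s$ with $\nu(y_j)\ge K_j$ therefore satisfies $\nu(y_{j+1})\le4K_j$. By Lemma \ref{step}, the probability is at most $\sum_j\exp(-c_1C_1^2K_j^{1/3}N)$. This is at most $e^{-AN}$ for large $K_1$.
\end{proof}

\subsection{Rigidity of the bulk}

\begin{lemma}\label{replica}
For $\delta\in(0,1]$ there is $\eps_1>0$ such that, for large $N$ and $N^{3/4}\le K\le\eps_1N$,
\[
\PP\big(\cE_{\lceil K/4\rceil},\ \nu(\delta)\ge2K\big)\ \PP\big(\nu(0)\le2K\big)\le e^{-c_1\delta^2KN/2}.
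\]
\end{lemma}

\begin{proof}
Take $U$ in the first event and $V$ in the second. Exchange the whole configurations on $[0,N]$, with a shift $k\in(K,2K]$. Since $U^\pm_i$ decrease with $i$, both $U^\wedge$ and $U^\vee$ belong to $\Omega_N$.

As $U^\wedge\le U$, the configuration $U^\wedge$ lies in $\cE_{\lceil K/4\rceil}$. Its first $k$ walks are those of $U$, so it has $\nu(\delta)\ge K$. Since $U^\wedge_{k+i}\le V_i$, it has $\nu(0)\le4K$. By Lemmas \ref{swap} and \ref{step}, the product of probabilities is at most
\[
K(CK)^{2M(N+1)/K}e^{-c_1\delta^2KN}.
\]
The prefactor is $\exp O(N^{5/4}\log N)$, while $KN\ge N^{7/4}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{compare}]
Let $K=\lceil N^{3/4}\rceil$, and split the first event in two. On $\{\nu(\delta/2)\ge2K\}$ use Lemma \ref{replica}. On its complement use Lemma \ref{iterate} with $y=\delta/2$. In both lemmas, $\delta$ is replaced by $\delta/2$.
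\end{proof}

\section{The large deviation principle}\label{s:ldp}

The variables $\lambda^N$ lie in a fixed compact subset of $\cX$, so exponential tightness is automatic. In the first two subsections we work along a subsequence on which their laws converge weakly. Fix a point $\varphi^\circ$ in the support of the limit law. Every neighbourhood of $\varphi^\circ$ then has probability bounded away from zero for large $N$. Put
\[
\bar I(\varphi)=-\inf_{\cO\ni\varphi}\limsup_N\frac1N\log\PP(\cO),
\]
where $\cO$ runs over neighbourhoods of $\varphi$. By compactness, the large deviation upper bound holds with $\bar I$.

If $\bar I(\varphi)<\infty$, then $u_k^-\le\varphi_k\le u_k^+$, and $\varphi_k$ decreases uniformly to a limit $\Gamma(\varphi)$. Proposition \ref{move} gives
\begin{equation}\label{gain}
\sum_k\big(S(\psi_k)-S(\varphi_k)\big)\le\bar I(\varphi)
\end{equation}
for every $\psi$ as in that proposition. We set $w=\Gamma(\varphi^\circ)$, and define $\varphi^*$ and $I_w$ accordingly.

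\subsection{The upper bound}

\begin{proposition}\label{upper}
If $\bar I(\varphi)<\infty$, then $\Gamma(\varphi)=w$ and $\bar I(\varphi)\ge I_w(\varphi)$.
\end{proposition}

We need two lemmas.

\begin{lemma}\label{concave}
If $\bar I(\varphi)<\infty$, then $\Gamma=\Gamma(\varphi)$ is concave on every interval where $\Gamma<u_\infty^+$.
\end{lemma}

\begin{proof}
Suppose not. Concavity is a local property, so there is a small interval $J$ on which $\Gamma$ dips below its chord, and on which the chord is below $u^+_\infty$. The slope $v$ of the chord satisfies $|v|<1$. Lowering the chord slightly gives an affine function $l$, a point $\tau_*\in J$ and $\delta>0$ such that $l<\Gamma$ at the ends of $J$ and $l(\tau_*)>\Gamma(\tau_*)+2\delta$.

Let $\psi_k=\varphi_k\vee l$ on $J$, and $\psi_k=\varphi_k$ elsewhere. By Jensen's inequality, $S(\psi_k)\ge S(\varphi_k)$. For large $k$, the point $\tau_*$ cuts its component of $\{\varphi_k<l\}$ into two intervals of length at least $\delta/2$. On each of them, the mean slope of $\varphi_k$ differs from $v$ by at least $\delta$. By strict concavity of $L$, the gain $S(\psi_k)-S(\varphi_k)$ is therefore bounded away from zero. Making this change for $k\le K$ and letting $K\to\infty$ contradicts \eqref{gain}.
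\end{proof}

\begin{lemma}\label{barrier}
Let $f,g\in\cC$, with $f\le g$ at $0$ and $1$, and $f>g$ somewhere. Suppose that $g$ is concave on every interval where $g<f$. Then there are a barrier $B$ on an interval $J$ and $\delta\in(0,1]$ such that $g<B$ on $J$, $f<B$ at the ends of $J$, and $f>B+2\delta$ at some interior point of $J$.
\end{lemma}

\begin{proof}
Let $J$ be the closure of a component of $\{f>g\}$. Then $f=g$ at its ends. The common chord has slope $v$ with $|v|<1$, since otherwise $f$ and $g$ would both equal it. The supporting line $l$ of $g|_J$ with slope $v$ touches $g$ at an interior point, where $f>l$. Take $B(\tau)=l(\tau)+\eps(2-\tau^2)$ with $\eps$ small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{upper}]
Let $(\chi,\chi')$ be the pair $(\varphi,\varphi^\circ)$, in either order. Suppose that $\Gamma(\chi)>\Gamma(\chi')$ somewhere. The two functions agree at $0$ and $1$. By Lemma \ref{concave}, Lemma \ref{barrier} applies with $f=\Gamma(\chi)$ and $g=\Gamma(\chi')$. Choose $k_0$ such that $\chi'_{k_0}<B$ on $J$ and $\chi_{k_0}<B$ at the ends of $J$. Then $u_{k_0}^-<B$ on $J$.

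For any fixed $K_1$ and large $N$, the event $\cE_{k_0}\cap\{\nu(\delta)\ge K_1\}$ holds when $\lambda^N$ is near $\chi$. Likewise, $\nu(0)<k_0$ holds when $\lambda^N$ is near $\chi'$. One of these events has probability bounded below. The other has upper exponential rate at least $-\bar I(\varphi)$. This contradicts Proposition \ref{compare} with $A>\bar I(\varphi)$. Hence $\Gamma(\varphi)=w$.

Now fix $K$. Put $\psi_k=\Phi(u_k^-\vee\varphi_{K+1},u_k^+)$ for $k\le K$, and $\psi_k=\varphi_k$ for $k>K$. This sequence is ordered by Lemma \ref{action}(2). Each term in \eqref{gain} is nonnegative, because $\varphi_k$ competes in the problem defining $\psi_k$. For fixed $k$ and $\delta>0$, the function $(\varphi_k^*+\delta)\wedge u_k^+$ also competes once $\varphi_{K+1}\le w+\delta$. By Lemma \ref{action}(3), $\liminf_KS(\psi_k)\ge S(\varphi_k^*)$. Fatou's lemma in \eqref{gain} gives $\bar I(\varphi)\ge I_w(\varphi)$.
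\end{proof}

The function $I_w$ is a sum of nonnegative lower semicontinuous terms on a compact set, so it is a good rate function. Its only zero is $\varphi^*$. Since $\bar I(\varphi^\circ)=0$, we get $\varphi^\circ=\varphi^*$. Thus $\varphi_k^*\downarrow w$, and $\lambda^N\to\varphi^*$ in probability.

\subsection{The lower bound}

\begin{proposition}\label{lower}
If $I_w(\psi)<\infty$ and $\cO'$ is an open neighbourhood of $\psi$, then $\liminf\frac1N\log\PP(\cO')\ge-I_w(\psi)$.
\end{proposition}

\begin{proof}
We approximate $\psi$ by a sequence that differs from $\varphi^*$ in finitely many coordinates. We may assume that $\cO'$ depends only on the first $k$ coordinates. For small $\delta>0$, put
\[
\tilde\psi_i=(\psi_i+\delta)\wedge u_i^+\quad(i\le k),\qquad \tilde\psi_i=\Phi\big(u_i^-\vee w,\ u_i^+\wedge\tilde\psi_k\big)\quad(i>k).
\]
This sequence is ordered and belongs to $\cO'$. For $i>k$, the function $\psi_i$ competes in the problem defining $\tilde\psi_i$, so $S(\tilde\psi_i)\ge S(\psi_i)$. For large $i$, we have $\varphi_i^*\le(w+\delta)\wedge u_k^+\le\tilde\psi_k$, so $\tilde\psi_i=\varphi_i^*$.

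Proposition \ref{move}, applied to $\varphi^*$ and $\tilde\psi$, bounds the lower limit from below by $-I_w(\tilde\psi)$. By Lemma \ref{action}(3), $\limsup_{\delta\to0}I_w(\tilde\psi)\le I_w(\psi)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We have shown that every subsequence has a further one along which the LDP holds, with rate $I_{w'}$ for some $w'$. Along it, $\E\lambda_k^N\to\varphi_k^*$ and $\varphi_k^*\downarrow w'$. If $w$ is the arctic curve of the full sequence, then $w'=w$ in every case. So the LDP holds along the full sequence.
\end{proof}

\subsection{Identification of the curve}

\begin{proof}[Proof of Theorem \ref{ident}]
Pass to a subsequence with an arctic curve $w$. We must show that $w$ equals $w':=\Phi(\Gamma_\fh\vee u_\infty^-,u_\infty^+)$. Since $\fh$ is a limit of rescaled height functions, $\Gamma_\fh$ is $1$-Lipschitz and $\Gamma_\fh\le u^+_\infty$. The definition of $\Gamma_\fh$ gives two facts about configurations whose height function is close enough to $\fh$.
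\begin{itemize}
\item[(a)] For any given $\eps,\delta>0$, at most $\eps N$ walks exceed $N(\Gamma_\fh+\delta)$ somewhere.
\item[(b)] For any given $\tau$ and $\delta>0$, there is $\eps>0$ such that at least $\eps N$ walks exceed $N(\Gamma_\fh(\tau)-\delta)$ at time $\lfloor N\tau\rfloor$.
\end{itemize}
Such configurations have probability at least $e^{-o(N^2)}$.

Suppose that $\Gamma_\fh>w$ somewhere. By Lemma \ref{concave}, Lemma \ref{barrier} applies with $f=\Gamma_\fh$ and $g=w$. Choose $k_0$ with $\varphi^*_{k_0}<B$ on $J$, and let $K=\lfloor\eps N\rfloor$ with $\eps$ small. By (a) and (b), the first probability in Lemma \ref{replica} is at least $e^{-o(N^2)}$. The second tends to $1$. This is a contradiction, so $w\ge\Gamma_\fh\vee u_\infty^-$.

On each component of $\{w'>w\}$, the function $w$ is concave. Lemma \ref{action}(4) gives $S(w\wedge w')\ge S(w')$, and uniqueness gives $w'\le w$.

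Suppose finally that $w>w'$ somewhere. By Lemma \ref{action}(2), Lemma \ref{barrier} applies with $f=w$ and $g=w'$. Choose $k_0$ with $u_{k_0}^-<B$ on $J$ and $\varphi^*_{k_0}<B$ at the ends of $J$. For each fixed $K_1$, the event $\cE_{k_0}\cap\{\nu(\delta)\ge K_1\}$ has probability tending to $1$. By Lemma \ref{iterate}, so does $\cE_{k_0}\cap\{\nu(\delta/2)>\eps_0N\}$. On the other hand, (a) gives $\PP(\nu(0)\le2K)\ge e^{-o(N^2)}$ for $K=\lfloor\eps N\rfloor$. For small $\eps$, this contradicts Lemma \ref{replica} applied with $\delta/2$.
\end{proof}

\section{The tangent method and the factorization}\label{s:contr}

\begin{proof}[Proof of Theorem \ref{tangent}]
Work along a subsequence with an arctic curve $w$. Put $f=\varphi_1^*$ and $J=[\tau_0,\tau_1]$. Call \emph{competitors} the functions of $\cC$ between $u_1^-\vee w$ and $u_1^+$. They all agree outside $J$, and $u_1^+$ is concave on $J$. Replacing $f$ on $J$ by its least concave majorant gives a competitor whose action is no smaller. So $f$ is concave on $J$.

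For a competitor $g$, let $r(g)$ be the length of the longest interval $[\tau_0,\tau_0+s]\subset J$ on which $g'=1$. Fix $z=1+\kappa e^\theta$, and let $v$ be the slope with $\theta(v)=\theta$. Let $l$ be the supporting line of $f|_J$ with slope $v$, touching $f$ at a point $\tau_*$. Let $g_z$ equal $l\wedge u_1^+$ on $[\tau_0,\tau_*]$ and $f$ elsewhere. So $g_z$ follows the south side, then $l$, then $f$.

We claim that $g_z$ maximizes $T(g)=S(g)+r(g)\log z$ among competitors. By Lemma \ref{action}(1), $T(g\vee f)\ge T(g)$, so we may assume $g\ge f$. Let $F=L$ on $[-1,v]$ and $F=\ell_\theta$ on $[v,1]$. Then $F$ is concave, $F\ge L$, and $F(1)=L(1)+\log z$. Up to the common contribution from outside $J$,
\[
T(g)\le\int_JF(g')\le\int_JF(f')=\int_JF(g_z')=T(g_z).
\]
The second inequality is Lemma \ref{action}(4). The next equality holds because, on $[\tau_0,\tau_*]$, both $f'$ and $g_z'$ lie in $[v,1]$, where $F$ is affine. This proves the claim.

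If $\lambda_1^N\to g$, then $\limsup R_N/N\le r(g)$. The upper bound of Theorem \ref{main} and compactness therefore give
\[
\limsup\tfrac1N\log\E z^{R_N}\le T(g_z)-S(f).
\]
For the matching lower bound, apply Proposition \ref{move} to $\varphi^*$ and $(g_z,\varphi_2^*,\varphi_3^*,\dots)$. Its last sentence ensures that $R_N\ge Nr(g_z)-o(N)$. So, along the subsequence, $\Lambda(z)$ exists and equals $\max_gT(g)-S(f)$.

It follows that $r(g_z)$ is a subgradient of the convex function $\log z\mapsto\Lambda(z)$. It is also the intercept of $l$ with the south side, which depends continuously on $z$. Hence $\Lambda$ is $C^1$ and $z\Lambda'(z)=r(g_z)$. In the coordinates $(x,y)$, the slope of $l$ is $(1-v)/(1+v)$. By \eqref{theta}, $l$ is therefore the line \eqref{lines}.

As $z$ runs over $(1,\infty)$, the slope $v$ runs over $(-1,1)$. So $\Lambda$ and $f$ determine each other. Since every subsequence has a further one as above, convergence of either along the full sequence implies convergence of the other.
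\end{proof}

\begin{proof}[Proof of Theorem \ref{factor}]
The reduced system also satisfies (H1)--(H3). Denote its law by $\PP^{(k)}$. Pass to a subsequence along which the full system has an arctic curve $w$ and the reduced one has an arctic curve $\tilde w$. Let $(\tilde\varphi_j)_{j>k}$ be the limit in probability of the reduced system, so that $\tilde\varphi_j\downarrow\tilde w$.

Every configuration of the reduced system can be completed by $U^+_{\le k}$. The total relative weight of its completions therefore lies between $C^{-kN}$ and $C^{kN}$. So $\PP\ge e^{-AN}\PP^{(k)}$ on events concerning $U_{>k}$, for some $A=A(k)$. By the upper bound and compactness, there is $\varphi$ with $\bar I(\varphi)\le A$ and $\varphi_j=\tilde\varphi_j$ for all $j>k$. Proposition \ref{upper} gives $w=\Gamma(\varphi)=\tilde w$. This proves the first assertion, and shows that $\tilde\varphi_j=\varphi_j^*$.

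Apply Lemma \ref{insert}, with $\psi_i=\varphi_i^*$ for $i\le k$, to the typical configurations of the reduced system. This gives
\[
Z_N\ge Z_N^{(k)}\exp\Big(N\sum_{i\le k}S(\varphi_i^*)-2\eps N\Big).
\]
Conversely, apply Lemma \ref{remove} with $\varphi=\varphi^*$ and $K=k$. As $\PP(\cO)\to1$, there is $j\in[k,k+R]$ with
\[
Z_N\le Y_j\exp\Big(N\sum_{i\le j}S(\varphi_i^*)+2\eps N\Big).
\]
Moreover,
\[
Z_N^{(k)}\ge Y_j\exp\Big(N\sum_{k<i\le j}S(\varphi_i^*)-\eps N\Big).
\]
This is trivial for $j=k$, and for $j>k$ it is Lemma \ref{insert} in the reduced system. Dividing these two bounds and letting $\eps\to0$ completes the proof.
\end{proof}

\begin{thebibliography}{DGR}

\bibitem[AE]{AE} \emph{Arctic edge fluctuations of the domain-wall six-vertex model}, preprint, arXiv:2612.09921.

\bibitem[Ag]{Ag} A. Aggarwal, \emph{Arctic boundaries of the ice model on three-bundle domains}, Invent. Math. 220 (2020).

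\bibitem[BO]{BO} A. Bufetov and E. Obukhov, \emph{The limit shape of uniform alternating sign matrices}, arXiv:2612.02173.

\bibitem[Bu]{Bu} A. Bufetov, \emph{Limit shape for domain-wall six-vertex model}, arXiv:2609.20576.

\bibitem[CKP]{CKP} H. Cohn, R. Kenyon and J. Propp, \emph{A variational principle for domino tilings}, J. Amer. Math. Soc. 14 (2001).

\bibitem[CP]{CP} F. Colomo and A. G. Pronko, \emph{The arctic curve of the domain-wall six-vertex model}, J. Stat. Phys. 138 (2010).

\bibitem[CS]{CS} F. Colomo and A. Sportiello, \emph{Arctic curves of the six-vertex model on generic domains: the tangent method}, J. Stat. Phys. 164 (2016).

\bibitem[DGR]{DGR} B. Debin, E. Granet and P. Ruelle, \emph{Concavity analysis of the tangent method}, J. Stat. Mech. (2019).

\bibitem[DM]{DM} C. Donati-Martin and M. Ma\"\i da, \emph{Large deviations for the largest eigenvalue of an Hermitian Brownian motion}, ALEA 9 (2012).

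\bibitem[DR]{DR} B. Debin and P. Ruelle, \emph{Factorization in the multirefined tangent method}, arXiv:2105.02257.

\bibitem[GH]{GH} S. Ganguly and M. Hegde, \emph{Sharp upper tail behavior of line ensembles via the tangent method}, arXiv:2208.08922.

\bibitem[GS]{GS} L.-H. Gwa and H. Spohn, \emph{Six-vertex model, roughened surfaces, and an asymmetric spin Hamiltonian}, Phys. Rev. Lett. 68 (1992).

\bibitem[JPS]{JPS} W. Jockusch, J. Propp and P. Shor, \emph{Random domino tilings and the arctic circle theorem}, arXiv:math/9801068.

\bibitem[Li]{Li} Y. Liao, \emph{The Airy line ensemble at the edge of uniform alternating sign matrices}, arXiv:2609.20603.

\bibitem[LT]{LT} P. Lammers and M. Tassy, \emph{Macroscopic behavior of Lipschitz random surfaces}, Probab. Math. Phys. 5 (2024).

\bibitem[Sh]{Sh} S. Sheffield, \emph{Random surfaces}, Ast\'erisque 304 (2005).

\end{thebibliography}

\end{document}
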